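\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\nnegrk}{rk_{+}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}

\title[Tractable Three-Dimensional Polytopes]{Small Extended Formulations for Tractable Three-Dimensional Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for polytopes in $\R^3$ with $b$-bit integer vertices, the extension complexity and the Boolean circuit complexity of linear optimization are bounded by polynomials in each other and in $b$. So in dimension three, polynomial-time optimization implies an exact extended formulation of polynomial size. For example, the convex hull of the integer points in a ball of radius $n$ has one of size $(\log n)^{O(1)}$. The proof cuts the slack matrix into tiles by means of a saddle function, and glues factorizations of the tiles with a fingerprint. We also show that the statement fails in dimension five.
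\end{abstract}

\maketitle

\section{Introduction}

A small extended formulation reduces linear optimization over a polytope to a small linear program. Since the work of Yannakakis~\cite{Yannakakis}, a guiding question has been the converse: does efficient optimization imply a small extended formulation? Rothvo\ss{}~\cite{Matching} showed that it does not for the matching polytope, whose dimension grows with the input. The question is just as meaningful in fixed dimension, where a polytope with $b$-bit coordinates can have $2^{\Omega(b)}$ vertices and facets.

In fixed dimension, the classical exponential savings come from symmetry. Reflections give formulations of size $O(\log n)$ for regular $n$-gons~\cite{BN,KP,FRT}. Bogomolov, Fiorini, Maksimenko and Pashkovich~\cite{BFMP} used them to obtain size $O(\log n)^{\lfloor d/2\rfloor}$ for the cyclic polytope with nodes $1,\ldots,n$, and noted that their construction needs consecutive nodes. Without symmetry, the bounds in the literature are powers of the number $n$ of vertices, such as $O(n^{2/3})$ for polygons~\cite{Shitov} and $\Theta(\sqrt n)$ for random polytopes~\cite{KSZ}. They do not tell us which polytopes have small formulations.

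We determine these polytopes in dimension three. Let $\cc(P)$ be the size of a smallest Boolean circuit that optimizes linear functions over $P$. We prove that every polytope $P\subseteq\R^3$ with $b$-bit integer vertices satisfies
\[
 \xc(P)\le \cc(P)^{O(1)}\qquad\text{and}\qquad \cc(P)\le(\xc(P)+b)^{O(1)}
\]
(Theorem~\ref{thm:main}). The first inequality is the main one. It cannot be extended to dimension five, where the two-variable analogue of the cyclic polygon is a counterexample. Dimension four remains open.

As an application, take any bounded convex set in $\R^3$ given by polynomial inequalities. The convex hull of its integer points is the projection of a polytope with polynomially many facets in the length of the description. For the ball of radius $n$, this hull has $\Theta(n^{3/2})$ vertices~\cite{BL} and extension complexity $(\log n)^{O(1)}$.

The geometric difficulty in dimension three is that a facet may contain exponentially many vertices while a vertex lies on exponentially many facets. We nevertheless cover the small entries of the slack matrix, at every scale, by tiles such that each vertex and each facet meets only $O(b)$ of them. There are exponentially many tiles, so their factorizations cannot simply be added. We superimpose them instead, and use the optimization circuit to show that the resulting errors can be absorbed.

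\subsection{Polytopes, Circuits and Nonnegative Factorizations}

The \emph{extension complexity} $\xc(P)$ is the least number of facets of a polytope that projects affinely onto $P$. A \emph{slack matrix} $M$ of $P$ has a row for each vertex $x$, a column for each inequality $\ip{a_j}{z}\le\gamma_j$ of a linear description, and entries $\gamma_j-\ip{a_j}{x}$. The \emph{nonnegative rank} $\nnegrk(M)$ is the least number of nonnegative rank-one matrices with sum $M$. By~\cite{Yannakakis}, $\xc(P)\le\nnegrk(M)\le\xc(P)+1$, and this stays true if further points of $P$ and further valid inequalities are added.

Fix the dimension $d$ and let $b\ge2$. A \emph{$b$-bit polytope} has its vertices in the grid $\{0,\ldots,2^b-1\}^d$. It is described by inequalities with $O(b)$-bit integer coefficients. Circuits have fan-in two, and their size counts the inputs. We define $\cc(P)$ as the least size of a circuit that computes $\max_{z\in P}\ip{c}{z}$ for all $c\in\Z^d$ with $\|c\|_\infty\le2^{\kappa b}$, where $\kappa=\kappa(d)$ is a large constant. In particular $\cc(P)\ge b$.

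With polynomial overhead, such a circuit finds an optimal vertex for every rational objective. Indeed, the algorithm of Frank and Tardos~\cite{FT} replaces the objective by an $O(b)$-bit integer vector $c$ that orders the grid points in the same way. The last $db$ bits of the optimum for $2^{db}c+(1,2^b,\ldots,2^{(d-1)b})$ then spell out an optimal vertex. By the equivalence of optimization and separation~\cite{GLS}, we can also optimize over the intersection of $P$ with a rational halfspace.

Given a parameter $N\ge2$, we call a matrix \emph{cheap} if it is nonnegative with nonnegative rank $N^{O(1)}$. We write $A\preceq B$ if $B-A$ is cheap. All implied exponents are absolute constants. In such relations, products are entrywise and a number stands for a constant matrix. We use three rules.

\begin{enumerate}
\item[(R1)] A sum of $N^{O(1)}$ cheap matrices is cheap, and so is a product of two cheap matrices (see~\cite[Lemma~2]{BFMP}).
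\item[(R2)] In a \emph{short protocol}, a player who knows the row and a player who knows the column deterministically exchange $O(\log N)$ bits. This partitions the matrix into $N^{O(1)}$ submatrices, called \emph{cells}. A relation $A\preceq B$ can be checked cell by cell. In particular, a nonnegative matrix that is constant on each cell is cheap (compare~\cite{FFGT}).
\item[(R3)] If $\pm A\preceq B$ and $C(x,y)=\alpha(x)\beta(y)$ with $|\alpha|,|\beta|\le1$, then $\pm CA\preceq B$.
\end{enumerate}
Rule (R3) follows from the identities $2(1\pm C)=(1+\alpha)(1\pm\beta)+(1-\alpha)(1\mp\beta)$ and $2(B\pm CA)=(1\pm C)(B+A)+(1\mp C)(B-A)$. The players in (R2) have unlimited computing power.

\section{Fingerprints}

The identity matrix on bit strings has exponential rank. In this section we construct a cheap substitute for it. Fix integers $m\le S\le N^{O(1)}$ and a number $\eta$ with $N^{-O(1)}\le\eta\le1/2$.

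The collision probability of a good hash family is cheap, and it is small off the diagonal. We need it to be small in the stronger sense of $\preceq$. Our hash is a variant of tree hashing~\cite{WC}, and its analysis borrows the biased walk on a tree from~\cite{FRPU}. Let $D_j(u,\bar u)$ be $1$ if $u_j\ne\bar u_j$ and $0$ otherwise.

\begin{lem}\label{lem:hash}
There is a matrix $E$, indexed by $u,\bar u\in\{0,1\}^S$, such that $E(u,\bar u)$ depends only on $u\oplus\bar u$, $E(u,u)=1$, $0\preceq E\preceq1$, and $D_jE\preceq\frac{\eta}{3S}D_j$ for every $j$.
\end{lem}

\begin{proof}
Choose an even $\ell=O(\log N)$ with $2^{\ell/2}\ge S$ and $2^{-\ell}\le\eta/(3S)$. Take a complete binary tree with levels $0$ (the leaves) to $\ell$. Each node holds an element of the field $\mathbb F_{256}$. Initially the first $S$ leaves hold the bits of $u$, and all other nodes hold zero.

In round $k=1,\ldots,\ell$, each node whose level has the parity of $k$ is the \emph{top} of a \emph{block}, which consists of this node and its children, if it has any. We draw $r,r'\in\mathbb F_{256}$ uniformly and independently. In every block with children, we add to the top $r$ times the left child plus $r'$ times the right child. The \emph{fingerprint} of $u$ is the final content of the leftmost nodes of the levels $\ell/2,\ldots,\ell$. All other nodes of these levels hold zero.

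Let $E(u,\bar u)$ be the probability that $u$ and $\bar u$ have the same fingerprint under the same random choices. The fingerprint is linear in $u$, has $O(\ell)$ bits, and uses $O(\ell)$ random bits. This gives all claims but the last.

Restrict to one of the two cells with $u_j\ne\bar u_j$. We keep a marker on a node where the two computations differ, starting at leaf $j$. In each round, consider the block containing the marker. If its top differs after the update, we put the marker on the top. Otherwise the round is \emph{bad}. If no child differs, then the top differed before the update and still does, so the round is not bad. If some child differs, the round is bad with probability $1/256$, and in that case we put the marker on the first such child.

For fixed random choices, the players can follow the marker by exchanging the marked block at the start of each round. This is a short protocol. Let $n_k$ be the number of bad rounds among the first $k$, and let $\Phi_k(u,\bar u)$ be the expectation of $256^{n_k}$. Given the first $k-1$ rounds, the expectation of $256^{n_k}$ is at most $2\cdot256^{n_{k-1}}$, and both numbers are determined by the first $k$ exchanges. Averaging gives $\Phi_k\preceq2\Phi_{k-1}$, and hence $\Phi_\ell\preceq2^\ell$.

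The top of the marked block rises by one level after a good round and falls by one after a bad round. So the marker ends at level at least $\ell-2n_\ell$, and equal fingerprints force $n_\ell>\ell/4$. Letting the players also exchange their fingerprints, we obtain $E\preceq256^{-\ell/4}\Phi_\ell\preceq2^{-\ell}$ on our cell.
\end{proof}

From now on we apply $E$ to strings of length $m$, padded with zeros. A function on $\{0,1\}^m$ is \emph{easy} if it has a circuit of size at most $S$. A rational value is to be output as a quotient $\nu/\omega$ of two finite binary fractions with $1\le\omega<2$.

The next lemma passes from bits to easy functions. We fingerprint the whole computation, so that the errors of the gates add up instead of multiplying. This idea comes from the no-signaling proofs of Kalai, Raz and Rothblum~\cite{KRR}.

\begin{lem}\label{lem:circuit}
The matrix $E$ has the following properties.
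\begin{enumerate}
\item[(a)] Let $\phi$ be easy. On a cell where $\phi(u)$ and $\phi(\bar u)$ are constant and different, $E\preceq2\eta(1-E)$.
\item[(b)] $E(1-E)\preceq2m\eta(1-E)$.
\item[(c)] If $\phi$ is easy with rational values in $[0,1]$, then $\pm(\phi(u)-\phi(\bar u))E\preceq8\eta(1-E)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a circuit with gates $1,\ldots,s$ in topological order, inputs first, where $s\le S$. Let $G_k$ be the $0/1$ matrix indicating that gate $k$ has different values on $u$ and $\bar u$. Let $E_k$ be the matrix of Lemma~\ref{lem:hash} applied to the values of the first $k$ gates, padded with zeros. Then $E_0=1$ and $E_m=E$. Since $E_k=E_{k-1}$ wherever $G_k=0$,
\begin{equation}\label{eq:gate}
 E_{k-1}-E_k=G_k(E_{k-1}-E_k)\preceq G_kE_{k-1}.
\end{equation}
If gate $k>m$ reads the gates $j,j'<k$, then $G_k\preceq G_j+G_{j'}$ by (R2). Hence $E_{k-1}-E_k\preceq2\eta/(3S)$ by Lemma~\ref{lem:hash}, and summing gives $E\preceq E_s+2\eta/3$. Multiply this by any $G_j$ and use Lemma~\ref{lem:hash} again to get $G_jE\preceq\eta G_j$. Equivalently, $(1-\eta)G_jE\preceq\eta G_j(1-E)$, and so
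\begin{equation}\label{eq:bit}
 G_jE\preceq2\eta(1-E).
\end{equation}
This proves (a). Summing \eqref{eq:gate} over the inputs gives $1-E\preceq G_1+\cdots+G_m$, and with \eqref{eq:bit} this proves (b).

For (c), each binary digit $\psi$ of $\nu$ or $\omega$ is the value of a gate $j$, and $\pm(\psi(u)-\psi(\bar u))\preceq G_j$. The weights of the digits of each number sum to less than $2$. So \eqref{eq:bit} gives $\pm(\nu(u)-\nu(\bar u))E\preceq4\eta(1-E)$, and likewise for $\omega$. Now apply (R3) to
\[
 \phi(u)-\phi(\bar u)=\frac{1}{\omega(u)}\big(\nu(u)-\nu(\bar u)\big)-\frac{\phi(\bar u)}{\omega(u)}\big(\omega(u)-\omega(\bar u)\big).\qedhere
\]
\end{proof}

\section{Three-Dimensional Polytopes}\label{sec:geometry}

In this section $P\subseteq\R^3$ is an arbitrary $b$-bit polytope, not necessarily full-dimensional. We describe where its slack matrix is small.

\subsection{A saddle function}

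Split the inequalities describing $P$ into six classes, according to the position and sign of a coefficient of the normal vector with largest absolute value. It suffices to factorize the columns of one class. After a symmetry of the grid, these inequalities read
\[
 z_3\ge y_0+y_1z_1+y_2z_2,\qquad |y_1|,|y_2|\le1,
\]
where $y_0,y_1,y_2$ have a common denominator of size $2^{O(b)}$. Let $M(x,y)$ be the slack of the vertex $x$ in the inequality $y$. The function
\[
 g(s,t):=\min_{z\in P}\big(z_3-tz_2+|z_1-s|\big),\qquad (s,t)\in\R^2,
\]
is convex in $s$ and concave in $t$. Put
\[
 A_x(t):=x_3-tx_2-g(x_1,t),\qquad B_y(s):=g(s,y_2)-y_0-y_1s.
\]
Both functions are convex and nonnegative, the second because $|y_1|\le1$. Moreover,
\[
 M(x,y)=A_x(y_2)+B_y(x_1).
\]
Thus, in the $(s,t)$-plane, a vertex has a vertical segment on which $A_x$ is small, and an inequality has a horizontal segment on which $B_y$ is small. The slack is small when the two segments meet.

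We measure the curvature of $g$ by the nonnegative second differences
\begin{align*}
 H(s,t;r)&:=g(s+r,t)+g(s-r,t)-2g(s,t),\\
 V(s,t;r)&:=2g(s,t)-g(s,t+r)-g(s,t-r).
\end{align*}
They are convex in $r$ and vanish at $r=0$, so $H/r$ and $V/r$ are nondecreasing for $r>0$. A function is \emph{$\delta$-flat} on an interval if it is within $\delta$ of an affine function there. Its second differences are then at most $4\delta$ in absolute value. A nonnegative concave function on an interval is at most twice its value at the midpoint. Hence $g(\cdot,t)$ is $H(s,t;r)$-flat on $[s-r,s+r]$, and similarly for $V$. A function of $(s,t)$ is \emph{biaffine} if it is affine in each variable.

\begin{lem}\label{lem:cross}
Let $q$ be the biaffine function that agrees with $g$ at the corners of $[s-r,s+r]\times[t-r',t+r']$. Then $|g-q|\le2\big(H(s,t;r)+V(s,t;r')\big)$ on this rectangle.
\end{lem}

\begin{proof}
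The function $G:=g-q$ is convex in $s$, concave in $t$, and zero at the corners. So it is nonnegative on the vertical sides and nonpositive on the horizontal sides. Therefore
\[
 H+V=G(s+r,t)+G(s-r,t)-G(s,t+r')-G(s,t-r')
\]
is a sum of four nonnegative terms. It follows that $G\le2(H+V)$ on the vertical sides, and by convexity on the whole rectangle. The lower bound is symmetric.
\end{proof}

\subsection{Tiles}

Consider a rectangle $R=I\times J$ with center $(s_R,t_R)$, \emph{width} $|I|$ and \emph{height} $|J|$. We write $2R=2I\times2J$ for the closed rectangle with the same center and doubled sides, and put
\[
 h(R):=H(s_R,t_R;|I|),\qquad v(R):=V(s_R,t_R;|J|).
\]
We build an infinite binary tree of half-open rectangles with root $R_0=I_0\times J_0:=[0,2^b)\times[-2,2)$. At the node $R$, we halve $I$ if $h(R)\ge v(R)$, and we halve $J$ otherwise. The intervals obtained from $I_0$ or $J_0$ by repeated halving are called \emph{dyadic}.

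Let $\eps_0=2^{O(b)}$ be a power of two that exceeds $h(R_0)+v(R_0)$, all values of the $A_x$ on $J_0$, and all values of the $B_y$ on $I_0$. Put $\eps_i:=2^{-i}\eps_0$. We use the levels $i=0,\ldots,L$, where $L=O(b)$ is chosen so that $10^4\eps_L$ is less than the reciprocal of the common denominator of each $y$.

A \emph{tile of level $i$} is a node with $h+v\le\eps_i$ none of whose proper ancestors has this property. If a rectangle is a tile of several levels, we treat these as different tiles. By Lemma~\ref{lem:cross}, a tile $R$ of level $i$ comes with a biaffine function $q_R$ such that
\begin{equation}\label{eq:flat}
 |g-q_R|\le2\eps_i\quad\text{on }2R.
\end{equation}
The halving rule is chosen so that long flat segments are not cut into short pieces.

\begin{lem}\label{lem:tiles}
The tiles have the following properties.
\begin{enumerate}
\item[(a)] The tiles of each level partition $R_0$. Each tile of level $i$ is cut into tiles of level $i+1$, its \emph{children}, by $O(1)$ halvings.
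\item[(b)] Let $(s,t)\in R_0$ and $C\ge1$. If $g(\cdot,t)$ is $C\eps_i$-flat on $[s-r,s+r]$, then the tile of level $i$ containing $(s,t)$ has width at least $\min\{|I_0|,r/(384C)\}$. The same holds with the two directions exchanged.
\end{enumerate}
\end{lem}

\begin{proof}
Under the hypothesis of (b), let $R=I\times J$ be a node containing $(s,t)$ at which $h+v>\eps_i$ and $I$ is halved. We claim that $r\le192C|I|$.

We may assume $r\ge2|I|$. Put $h:=h(R)$, so that $h\ge v(R)$ and $h>\eps_i/2$. The interval with center $s_R$ and radius $r/2$ lies in $[s-r,s+r]$, and hence $H(s_R,t;r/2)\le4C\eps_i\le8Ch$. Since $g(s_R,\cdot)$ is $v(R)$-flat on $2J$, we also have $V(s_R,t;|J|/2)\le4h$. Apply Lemma~\ref{lem:cross} to the rectangle with center $(s_R,t)$ and radii $r/2$ and $|J|/2$. It contains $(s_R,t_R)$, so $g(\cdot,t_R)$ is $24Ch$-flat on $[s_R-r/2,s_R+r/2]$. Thus
\[
 \frac{r}{2|I|}\,h\le H(s_R,t_R;r/2)\le96Ch,
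\]
which proves the claim. The claim for the other direction is symmetric.

Now let $R=I\times J$ be a tile of level $i$. By \eqref{eq:flat}, $g$ is $4\eps_{i+1}$-flat on the horizontal segment of radius $|I|/2$ and on the vertical segment of radius $|J|/2$ around every point of $R$. By the claim, each branch below $R$ has only $O(1)$ halvings in each direction before $h+v\le\eps_{i+1}$. This proves (a) by induction. For (b), apply the claim to the last proper ancestor of the tile whose width is halved, if there is one.
\end{proof}

A tile $I\times J$ of level $i$ is \emph{active for $x$} if $x_1\in I$ and $A_x\le5\eps_i$ somewhere on $J$. It is \emph{active for $y$} if $y_2\in J$ and $B_y\le5\eps_i$ somewhere on $I$. The root is active for all $x$ and $y$, and the parent of an active tile is active. Let $\tau_i(x)$ be half the largest height of a tile of level $i$ that is active for $x$, if there is one.

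\begin{lem}\label{lem:active}
There is an absolute constant $K\ge2$ such that the tiles of level $i$ active for $x$ have the following properties.
\begin{enumerate}
\item[(a)] For each such tile $I\times J$, we have $A_x\le36\eps_i$ on $2J$.
\item[(b)] There are $O(b)$ such tiles.
\item[(c)] Let $I\times J$ and $I^*\times J^*$ be two of them with $|J|\le|J^*|$. If $J$ and $J^*$ meet a common interval of length $\tau_i(x)$, then $|I|\ge|I^*|/K$.
\end{enumerate}
The analogues of (a) and (b) hold for the tiles active for $y$.
\end{lem}

\begin{proof}
(a) By \eqref{eq:flat}, some affine function lies between $A_x$ and $A_x+4\eps_i$ on $2J$. It is nonnegative on $2J$ and at most $9\eps_i$ at a point of $J$, so it is at most $36\eps_i$ on $2J$.

(b) Let $W$ be the interval $\{t\in\R:A_x(t)\le36\eps_i\}$. The function $g(x_1,\cdot)$ is $36\eps_i$-flat on $W$. By (a) and Lemma~\ref{lem:tiles}(b), every active tile $I\times J$ and every $t\in J$ satisfy
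\begin{equation}\label{eq:whitney}
 |J|\ge\min\big\{|J_0|,\ \Omega(\operatorname{dist}(t,\R\setminus W))\big\}.
\end{equation}
So an active tile of height $\rho<|J_0|$ has its side $J$ within distance $O(\rho)$ of an endpoint of $W$. The sides $J$ of the active tiles are disjoint, and hence each height occurs $O(1)$ times. By Lemma~\ref{lem:tiles}(a), there are $O(b)$ possible heights. The proofs of (a) and (b) for $y$ are symmetric.

(c) Choose $t'\in J$ and $t^*\in J^*$ at distance $\delta\le\tau_i(x)$. By (a), $|W|\ge4\tau_i(x)\ge4\delta$, so one of $t',t^*$ has distance at least $\delta$ from $\R\setminus W$. Now \eqref{eq:whitney} and $|J|\le|J^*|$ give $\delta=O(|J^*|)$. Put $r:=|I^*|/2$. The function
\[
 H(x_1,t;r)-2A_x(t)=g(x_1+r,t)+g(x_1-r,t)-2(x_3-tx_2)
\]
is concave in $t$. By \eqref{eq:flat} and (a), its absolute value on $J^*$ is $O(\eps_i)$. By concavity, it is bounded above by $O(\eps_i)$ at $t'$. Since $A_x(t')\le36\eps_i$, we get $H(x_1,t';r)=O(\eps_i)$. Lemma~\ref{lem:tiles}(b) at the point $(x_1,t')$ now gives $|I|=\Omega(|I^*|)$.
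\end{proof}

\subsection{Matches}

We next give the tiles short names, with which the players can look for a common active tile.

Call a dyadic subinterval of $J_0$ \emph{relevant for $x$} if, for some tile $I\times J$ active for $x$, it meets $J$ and has length at least $|J|/K$. There are $b^{O(1)}$ such intervals. Number the dyadic intervals of each length from left to right. The numbers that occur have $O(b)$ bits, so the product of their nonzero differences has $b^{O(1)}$ prime factors. Hence, modulo some prime $p_x\le b^{O(1)}$, distinct relevant intervals of equal length have distinct numbers. Define the subintervals of $I_0$ relevant for $y$, and the prime $p_y$, in the same way.

By splitting $M$ into $b^{O(1)}$ submatrices, we may assume that $p_x$ is the same for all rows and $p_y$ is the same for all columns. The \emph{residue} of a dyadic interval is its number modulo $p_xp_y$.

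The \emph{pattern} of a tile is its partition into children, rescaled to the unit square. There are $O(1)$ patterns. For a dyadic length $\tau$, let $J^\tau$ be the dyadic interval of length $\max\{|J|,\tau\}$ containing $J$. The \emph{signature} $\sigma_\tau(R)$ of a tile $R=I\times J$ consists of its width, its height, its pattern, and the residues of $I$, $J$ and $J^\tau$. It can be written with $O(\log b)$ bits.

A \emph{match of level $i$} for $(x,y)$ is a pair $(R,\bar R)$ of tiles of level $i$ such that $R$ is active for $x$, $\bar R$ is active for $y$, and $\sigma_\tau(R)=\sigma_\tau(\bar R)$ for $\tau=\tau_i(x)$. The two tiles of a match need not be equal. The next lemma implies that a match with equal tiles is the only match of its level, and it provides a short witness for this.

\begin{lem}\label{lem:unique}
For all dyadic lengths $\rho_1,\rho_2,\tau$ there is a function $\Psi$ on tiles with the following properties. It has $O(\log b)$ output bits and is computable in polynomial time from the corners of the tile. If $(R,\bar R)$ and $(R^*,\bar R^*)$ are distinct matches of level $i$ for $(x,y)$, the tile $R$ has width $\rho_1$ and height $\rho_2$, and $\tau_i(x)=\tau$, then $\Psi(R^*)\ne\Psi(\bar R^*)$.
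\end{lem}

\begin{proof}
For $R^*=I^*\times J^*$, let $\Psi(R^*)$ record the width and the height, and consider the pairs $(I^*,\rho_1)$, $(J^*,\rho_2)$ and $(J^*,\tau)$. For each of these pairs $(U,\rho)$ with $\rho\ge|U|/K$, let $\Psi$ also record the residues of the $O(1)$ dyadic intervals of length $\rho$ that meet $U$.

Suppose that $\Psi(R^*)=\Psi(\bar R^*)$. Write $R=I\times J$, $\bar R=\bar I\times\bar J$ and $\bar R^*=\bar I^*\times\bar J^*$.

Assume first that $\rho_2\ge|J^*|/K$. The interval $\bar J$ meets $\bar J^*$, as both contain $y_2$. So some dyadic interval $J'$ of length $\rho_2$ that meets $J^*$ has the residue of $\bar J$, which is the residue of $J$. Both $J$ and $J'$ are relevant for $x$, so $J=J'$. Since also $x_1\in I\cap I^*$, the tiles $R$ and $R^*$ meet, and therefore $R=R^*$. Symmetrically, $\rho_1\ge|I^*|/K$ implies $\bar R=\bar R^*$. Each of these two conclusions implies the other hypothesis. As the matches are distinct, both hypotheses fail.

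Thus $\rho_1<|I^*|/K$ and $\rho_2<|J^*|/K\le\tau$. The argument above, applied to $\bar J^\tau$ and $J^\tau$, shows that $J^\tau$ meets $J^*$. Now Lemma~\ref{lem:active}(c) gives $\rho_1\ge|I^*|/K$, a contradiction.
\end{proof}

\section{Extended Formulation}

We first factorize the matrix $M$ of Section~\ref{sec:geometry} and prove the converse bound. We then turn to dimension five.

\subsection{The case $d\le3$}

Put $N:=\cc(P)$. Number the children of a tile by a rule that depends only on its pattern. The \emph{address} of a tile is the sequence of child numbers leading to it, each written with the same number of bits, padded with zeros to length $m=O(b)$.

A value of $g$ is found by optimizing over $P\cap\{z_1\le s\}$ and over $P\cap\{z_1\ge s\}$. So for each level, a circuit of size $N^{O(1)}$ computes from the address of $R$ its corners, its pattern and $q_R$. Every function of an address used below is computed in polynomial time from these data for $R$, its parent and its children; on strings that are not addresses we let it be zero. We fix $S=N^{O(1)}$ so that all these functions are easy. We choose $\eta=b^{-O(1)}$ at the end. The factors $O(1)$ and $b^{O(1)}$ that multiply $\eta$ below do not depend on it.

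We need local coordinates on a tile $R=[s_0,s_1)\times[t_0,t_1)$ of level $i$. Let $\lambda_0,\lambda_1$ be the barycentric coordinates of $x_1$ with respect to $s_0,s_1$, and let $\mu_0,\mu_1$ be those of $y_2$ with respect to $t_0,t_1$. Put
\[
 \alpha_k:=\frac{x_3-t_kx_2-q_R(x_1,t_k)}{\eps_i},\qquad
 \beta_k:=\frac{q_R(s_k,y_2)-y_0-y_1s_k}{\eps_i},
\]
\[
 \xi_R:=(\lambda_0,\lambda_1,\alpha_0,\alpha_1),\qquad \zeta_R:=(\beta_0,\beta_1,\mu_0,\mu_1).
\]
Then $\xi_R=\Xi_R\hat x$ for $\hat x:=(1,x_1,x_2,x_3)$ and an invertible $4\times4$ matrix $\Xi_R$. Likewise, $\zeta_R$ is linear in $\hat y:=(-y_0,-y_1,-y_2,1)$. Since $q_R$ is biaffine, all real $x,y$ satisfy
\begin{equation}\label{eq:local}
 \eps_i\ip{\xi_R}{\zeta_R}=\ip{\hat x}{\hat y},
\end{equation}
and the right-hand side is the slack. By \eqref{eq:flat} and Lemma~\ref{lem:active}(a), $\|\xi_R\|_\infty\le38$ if $R$ is active for $x$, and $\|\zeta_R\|_\infty\le38$ if $R$ is active for $y$.

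If $R'$ is a child of $R$ and $\Theta:=\Xi_{R'}\Xi_R^{-1}$, then \eqref{eq:local} gives
\begin{equation}\label{eq:transition}
 \xi_{R'}=\Theta\xi_R,\qquad \zeta_R=\tfrac12\Theta^{\mathsf T}\zeta_{R'}.
\end{equation}
The entries of $\Theta$ and $\Theta^{-1}$ are $O(1)$. Indeed, $\Theta$ is block triangular. Up to transposition and a factor $2$, its diagonal blocks are changes of barycentric coordinates between nested intervals of comparable length. Its other entries are values of $(q_R-q_{R'})/\eps_{i+1}$ on the closure of $R$. This biaffine function is $O(1)$ on $R'$ by \eqref{eq:flat}, and hence on $R$.

For a pair $\pi=(R,\bar R)$ of tiles of the same level, let $E(\pi)$ be the value of $E$ at their addresses, and let $\Gamma(\pi):=\ip{\xi_R}{\zeta_{\bar R}}$. Here $\xi_R$ is evaluated at $x$ and $\zeta_{\bar R}$ at $y$.

Let $\pi$ be a match of level $i<L$. Its tiles have the same pattern, so there is exactly one number $c$ such that the $c$-th child $R'=I'\times J'$ of $R$ has $x_1\in I'$ and the $c$-th child $\bar R'=\bar I'\times\bar J'$ of $\bar R$ has $y_2\in\bar J'$. We call $\pi^+:=(R',\bar R')$ the \emph{successor} of $\pi$. Since $E$ depends only on the bitwise sum of the addresses, $E(\pi^+)=E(\pi)$. The match is \emph{terminal} if $R'$ is not active for $x$ or $\bar R'$ is not active for $y$.

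We define four matrices whose $(x,y)$ entries are sums over the matches of level $i$ for $(x,y)$:
\begin{align*}
 M_i&:=\eps_i\sum_\pi E(\pi)\Gamma(\pi), & Z_i&:=\sum_\pi E(\pi),\\
 T_i&:=\sum_{\pi\text{ terminal}}E(\pi), & F_i&:=\sum_\pi\big(1-E(\pi)\big).
\end{align*}
To handle such sums, let each player list his or her active tiles. There are at most $\Lambda=O(b^2)$ pairs of positions in the two lists. For a fixed pair of positions, $R$ depends only on $x$ and $\bar R$ only on $y$, so Lemma~\ref{lem:circuit} applies to their addresses. A short protocol decides whether they form a match, finds $c$, and decides whether the match is terminal. We may thus argue term by term and cell by cell. In particular, $Z_i$, $T_i$ and $F_i$ are cheap, and $F_i\preceq\Lambda$. At the root we have $M_0=M$ and $Z_0=1$.

The matrices $T_i$ will supply the main part of $M$, and the matrices $F_i$ will bound the errors.

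\begin{lem}\label{lem:step}
For $0\le i<L$,
\begin{align}
 Z_i&\preceq Z_{i+1}+T_i+2\eta F_i,\label{eq:Z}\\
 M_i&\succeq M_{i+1}+\eps_{i+1}T_i-O(\eta)\,\eps_i(F_i+F_{i+1}).\label{eq:M}
\end{align}
\end{lem}

\begin{proof}
Call a match of level $i$ \emph{lost} if it is not terminal and its successor is not a match. Call a match of level $i+1$ \emph{new} if it is not a successor. The map $\pi\mapsto\pi^+$ is a bijection from the matches of level $i$ that are neither terminal nor lost to the matches of level $i+1$ that are not new.

Put $\tau:=\tau_i(x)$ and $\tau':=\tau_{i+1}(x)$. The two tiles of a lost match differ in the signature $\sigma_{\tau'}$ of their $c$-th child. The two tiles of a new match differ in their last child number or in the signature $\sigma_\tau$ of their parent. Once $c$, $\tau$ and $\tau'$ have been communicated, these are fixed easy functions of the address, and the players can exchange their values. So Lemma~\ref{lem:circuit}(a) gives
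\begin{equation}\label{eq:lost}
 \sum_{\pi\text{ lost}}E(\pi)\preceq2\eta F_i,\qquad \sum_{\pi\text{ new}}E(\pi)\preceq2\eta F_{i+1}.
\end{equation}
The first relation implies \eqref{eq:Z}.

For a match $\pi=(R,\bar R)$ of level $i$, let $\Theta$ and $\bar\Theta$ be the matrices in \eqref{eq:transition} for the $c$-th children of $R$ and $\bar R$. Then
\[
 \eps_i\Gamma(\pi)-\eps_{i+1}\Gamma(\pi^+)=\eps_{i+1}\ip{(\bar\Theta-\Theta)\xi_R}{\zeta_{\bar R'}}.
\]
The vectors $\xi_R$ and $\zeta_{\bar R'}$ are bounded. For fixed $c$, the entries of $\Theta$ are bounded easy functions of the address of $R$, and those of $\bar\Theta$ are the same functions of the address of $\bar R$. Rescale them to $[0,1]$. Lemma~\ref{lem:circuit}(c) and (R3) then yield
\begin{equation}\label{eq:move}
 M_i\succeq\eps_{i+1}\sum_\pi E(\pi)\Gamma(\pi^+)-O(\eta)\,\eps_iF_i.
\end{equation}

Suppose that $\pi$ is terminal because $R'$ is not active for $x$. By \eqref{eq:flat}, the coordinates of $\xi_{R'}$ and $\zeta_{\bar R'}$ satisfy $\alpha_k\ge3$ and $\beta_k\ge-2$. Also $\lambda_k,\mu_k\ge0$ by the choice of $c$. Hence
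\[
 \Gamma(\pi^+)-1=\sum_{k=0}^1\lambda_k(\beta_k+2)+\sum_{k=0}^1(\alpha_k-3)\mu_k
\]
has nonnegative rank at most four on the cell, whether or not $R'=\bar R'$. The case that $\bar R'$ is not active for $y$ is symmetric. So the terminal matches contribute at least $\eps_{i+1}T_i$ to \eqref{eq:move}, in the sense of $\preceq$.

The other matches contribute $M_{i+1}$, plus the terms of the lost matches, minus the terms of the new matches. In these last two kinds of terms, $\Gamma$ is a scalar product of bounded vectors, so $\pm E\Gamma\preceq O(1)E$ by (R3). Now \eqref{eq:lost} gives \eqref{eq:M}.
\end{proof}

At the last level we use integrality. This is what makes the formulation exact.

\begin{lem}\label{lem:last}
We have $M_L\succeq-O(\eta)\,\eps_LF_L$.
\end{lem}

\begin{proof}
For a tile $R$ of level $L$, let $U_R$ be the span of all vectors $\Xi_Rw$ with $w\in\Z^4$ and $\|\Xi_Rw\|_\infty\le38$. Let $\Pi_R$ be the orthogonal projection onto $U_R$. If $R$ is active for $x$, then $\xi_R\in U_R$. If $R$ is active for $y$, then \eqref{eq:local} and linearity give $|\ip{w}{\hat y}|\le4\cdot38^2\eps_L$ for all these $w$. By the choice of $L$, this forces $\ip{w}{\hat y}=0$, and so $\Pi_R\zeta_R=0$. Every match $\pi=(R,\bar R)$ of level $L$ therefore satisfies
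\[
 \Gamma(\pi)=\ip{(\Pi_R-\Pi_{\bar R})\xi_R}{\zeta_{\bar R}}.
\]

The entries of $\Pi_R$ lie in $[-1,1]$, and they can be computed from $\Xi_R$ in polynomial time. To do so, collect linearly independent vectors $w$ one at a time. At each step, take an integer basis of the orthogonal complement of those found so far. For each basis vector $a$, look for $w\in\Z^4$ with $\|\Xi_Rw\|_\infty\le38$ and $\ip{a}{w}\ge1$. These are integer programs in four variables, which Lenstra's algorithm~\cite{Lenstra} solves in polynomial time. The claim now follows from Lemma~\ref{lem:circuit}(c) and (R3).
\end{proof}

\begin{lem}\label{lem:upper}
Every $b$-bit polytope $P\subseteq\R^3$ satisfies $\xc(P)\le\cc(P)^{O(1)}$.
\end{lem}

\begin{proof}
We have to show that $M$ is cheap. Put $T:=\sum_{i<L}\eps_iT_i$ and $F:=\sum_{i\le L}\eps_iF_i$. Summing \eqref{eq:M} and using Lemma~\ref{lem:last}, we get
\begin{equation}\label{eq:total}
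 M\succeq\tfrac12T-O(\eta)F.
\end{equation}
It remains to bound $F$ by $T$.

The product $F_iZ_i$ is the sum of $(1-E(\pi))E(\pi^*)$ over all ordered pairs of matches of level $i$. If $\pi=\pi^*$, then this term is $\preceq2m\eta(1-E(\pi^*))$ by Lemma~\ref{lem:circuit}(b). If $\pi\ne\pi^*$, the players communicate $\rho_1,\rho_2,\tau$ as in Lemma~\ref{lem:unique} and exchange the values of $\Psi$ on the tiles of $\pi^*$. These values differ, so Lemma~\ref{lem:circuit}(a) gives
\[
 (1-E(\pi))E(\pi^*)\preceq E(\pi^*)\preceq2\eta(1-E(\pi^*)).
\]
Altogether, $F_iZ_i\preceq2(m+\Lambda)\eta F_i$.

Summing \eqref{eq:Z} gives $1\preceq Z_i+\sum_{j<i}(T_j+2\eta F_j)$. Multiply this by $F_i$ and use $F_i\preceq\Lambda$ to obtain
\[
 F_i\preceq2(m+\Lambda)\eta F_i+\Lambda\sum_{j<i}(T_j+2\eta F_j).
\]
Now multiply by $\eps_i$ and sum over $i$. Since $\sum_{i>j}\eps_i\le\eps_j$,
\[
 F\preceq\Lambda T+(2m+4\Lambda)\eta F.
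\]
Let $\eta$ be a sufficiently small negative power of $b$. Then $F\preceq2\Lambda T$, and \eqref{eq:total} becomes $M\succeq(\frac12-O(\Lambda\eta))T\succeq0$.
\end{proof}

The converse needs an argument only because an extended formulation may have arbitrary real coefficients. We use the rounding method of Rothvo\ss{}~\cite{Rounding}, see also~\cite{FRT}.

\begin{lem}\label{lem:converse}
In every fixed dimension $d$, every $b$-bit polytope $P$ satisfies $\cc(P)\le(\xc(P)+b)^{O(1)}$.
\end{lem}

\begin{proof}
Take an integer description of $P$ with $O(b)$-bit coefficients, and a nonnegative factorization $\gamma_j-\ip{a_j}{x}=\ip{\alpha_x}{\beta_j}$ of rank $r\le\xc(P)+1$. Scale it so that each coordinate of the vectors $\alpha_x$ has maximum $1$. Then the entries of the $\beta_j$ are at most $2^{O(b)}$. Among the vectors $(\gamma_j,a_j,\beta_j)$, choose a basis $\mathcal B$ of their span that has maximum volume. By Cramer's rule, each of these vectors is a combination of $\mathcal B$ with coefficients in $[-1,1]$.

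For $j\in\mathcal B$, round $\beta_j$ to a rational vector $\tilde\beta_j$ with $\ell_1$-error at most $\delta$, and consider the system
\[
 \alpha\in[0,1]^r,\qquad |\gamma_j-\ip{a_j}{z}-\ip{\alpha}{\tilde\beta_j}|\le\delta\quad(j\in\mathcal B).
\]
Its projection to $z$ contains $P$, and it satisfies $\ip{a_j}{z}\le\gamma_j+2(r+d+1)\delta$ for all $j$. For the objectives in the definition of $\cc(P)$, a basic optimal dual solution for $P$ has $\ell_1$-norm $2^{O(b)}$. So for a suitable $\delta=2^{-O(b)}/(r+1)$, the optimum over the system is within $1/4$ of the integer optimum over $P$. The system has encoding length $(r+b)^{O(1)}$, and linear programming takes polynomial time~\cite{GLS}.
\end{proof}

\subsection{The case $d\ge5$}

Consider the two-variable analogue of the cyclic polygon,
\[
 Q_n:=\conv\{(i,j,i^2,ij,j^2):i,j\in\{0,\ldots,n\}\}\subseteq\R^5.
\]
Del Pia and Weismantel~\cite{DW} proved that a quadratic polynomial can be minimized over the integer points of a rational polygon in polynomial time. Hence $\cc(Q_n)=(\log n)^{O(1)}$. To bound $\xc(Q_n)$ from below, we compare two distributions on rectangles, as in~\cite{BFPS}. The comparison rests on the classical smoothing property of the Radon transform.

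\begin{lem}\label{lem:five}
We have $\xc(Q_n)=\Omega(\sqrt n/\log n)$.
\end{lem}

\begin{proof}
Let $n\ge36$. For a point $(s,t)\in[0,1]^2$ and a line with parameters $(a,c)\in[0,1/3]^2$, put $f:=(t'-a's'-c')^2$, where a prime denotes rounding down to a multiple of $1/n$. This is the slack of a point of $Q_n$ in a valid inequality, and $f\le1$. So $f=\sum_{k=1}^r\alpha_k(s,t)\beta_k(a,c)$ with $r\le\xc(Q_n)+1$ and step functions $\alpha_k,\beta_k$ taking values in $[0,1]$.

Let $\nu_\delta$ be the distribution in which $s,a,c$ are uniform and independent and $t=as+c+\delta$. We compare $\nu_0$ with $\nu_\delta$ for $\delta:=12/n$. Rounding changes $t-as-c$ by at most $3/n$. So $f\le9/n^2$ under $\nu_0$, and $81/n^2\le f\le225/n^2$ under $\nu_\delta$.

Let $U$ be a measurable set of points with indicator function $\chi$, and put $\psi(a,c):=\int\chi(s,as+c)\,ds$. The Fourier transform of $\psi(a,\cdot)$ at $\omega$ is $\hat\chi(-a\omega,\omega)$. Plancherel's theorem and the substitution $\omega'=-a\omega$ give
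\[
 \iint_{\R^2}|\psi(a,c+\delta)-\psi(a,c)|^2\,da\,dc
 =\iint_{\R^2}\frac{4\sin^2(\pi\delta\omega)}{|\omega|}\,|\hat\chi(\omega',\omega)|^2\,d\omega'\,d\omega\le4\pi\delta.
\]
By the Cauchy--Schwarz inequality, every measurable set $W$ of lines satisfies
\begin{equation}\label{eq:radon}
 \nu_\delta(U\times W)\le\nu_0(U\times W)+O(n^{-1/2}).
\end{equation}

Fix $k$. For integers $0\le l\le3\log_2n$, let $U_l:=\{2^{-l-1}<\alpha_k\le2^{-l}\}$, and define $W_l$ from $\beta_k$ in the same way. Outside the sets $U_l\times W_{l'}$ we have $\alpha_k\beta_k\le n^{-3}$. If $\nu_\delta(U_l\times W_{l'})>0$, then $2^{-l-l'}\le900/n^2$. The sum of $2^{-l-l'}$ over these pairs is $O(n^{-2}\log n)$. Applying \eqref{eq:radon} to each of them gives
\[
 \int\alpha_k\beta_k\,d\nu_\delta\le4\int\alpha_k\beta_k\,d\nu_0+O(n^{-5/2}\log n).
\]
Summing over $k$, we get $81/n^2\le36/n^2+O(rn^{-5/2}\log n)$.
\end{proof}

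Taking the product of $Q_n$ with a unit cube gives examples in all higher dimensions. Lemmas~\ref{lem:upper}, \ref{lem:converse} and~\ref{lem:five} now combine to the main result.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every $b$-bit polytope $P\subseteq\R^3$ satisfies
\[
 \xc(P)\le\cc(P)^C\qquad\text{and}\qquad\cc(P)\le(\xc(P)+b)^C.
\]
For every fixed $d\ge5$, there are $b$-bit polytopes $P\subseteq\R^d$ with $\cc(P)=b^{O(1)}$ and $\xc(P)=2^{\Omega(b)}$.
\end{thm}

\section{Concluding Remarks}

Khachiyan and Porkolab~\cite{KhP} proved that, in fixed dimension, a linear function can be optimized in polynomial time over the integer points of a convex set given by densely encoded polynomial inequalities. With Theorem~\ref{thm:main}, this gives the application stated in the introduction. Taking the integer hull of a large dilate, we also see that every fixed semialgebraic convex body in $\R^3$ is within Hausdorff distance $\eps$ of a polytope with extension complexity $(\log(1/\eps))^{O(1)}$. Ben-Tal and Nemirovski~\cite{BN} proved such a bound for Euclidean balls.

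For cyclic polytopes, consecutive nodes can be replaced by computable ones. Let $P^d_X:=\conv\{(i,\ldots,i^d):i\in X\}$, where $X\subseteq\{1,\ldots,n\}$ and $|X|>d$. The product argument of~\cite{BFMP} rests on Gale's evenness condition, and for every $X$ it gives $\xc(P^d_X)\le\xc(P^2_X)^{O(d)}$. Optimizing over $P^2_X$ reduces to finding the neighbors in $X$ of a given integer. If this can be done by circuits of size $(\log n)^{O(1)}$, then $\xc(P^d_X)=(\log n)^{O(d)}$.

The theorem also explains why explicit lower bounds are hard to obtain in low dimension, in contrast to the counting bounds of~\cite{FRT}. Suppose that membership in the sets $X_b\subseteq\{0,\ldots,2^b-1\}^3$ is in $\mathsf{NP}$. If $\mathsf{NP}\subseteq\mathsf{P/poly}$, then binary search gives $\cc(\conv X_b)=b^{O(1)}$. So a superpolynomial lower bound on $\xc(\conv X_b)$ would prove $\mathsf{NP}\not\subseteq\mathsf{P/poly}$.

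Earlier translations of computations into linear programs have different conclusions. A circuit gives a small polytope with the correct $0/1$ points~\cite{Yannakakis,Hrubes}, and a formula gives a strengthened relaxation~\cite{FHW}, but in general neither gives the convex hull. Black, Hertrich, Kober and Loho~\cite{BHKL} ask whether differences of two linear programs capture polynomial-time optimization better than a single one. In dimension three, a single one suffices.

Our exponent $C$ is large, and we have proved only that the formulation exists, not that it can be written down in polynomial time. Finally, we do not know what happens in dimension four. The tiles of the last level cover the zeros of the slack matrix by all-zero submatrices, with each row and column in $b^{O(1)}$ of them. Three facets of a $4$-polytope share at most two vertices. So such a cover in dimension four would bound the number of vertex--facet incidences by $b^{O(1)}$ times the total number of vertices and facets. This ties the remaining case to the fatness and complexity problems for $4$-polytopes~\cite{Ziegler}.

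\end{document}
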